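\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Problem}
\newcommand{\cc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ph}{\varphi}

\begin{document}
\title[Partitioning Dense Regular Set Systems]{On Partitioning Dense Regular Set Systems into Parallel Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cameron asked when a partial parallelism of the $h$-subsets of an $n$-set can be completed. For fixed $h$ and large $n$, we answer this for every collection of parallel classes that leaves a fixed positive proportion of the subsets unused. More generally, we characterize the $D$-regular $h$-uniform hypergraphs with $D=\Omega(n^{h-1})$ that have a $1$-factorization. The only obstructions come from labelings of the vertices by an abelian group under which all but $O(D)$ edges sum to zero.

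For $h\geq3$ it follows that regularity, $h\mid n$ and $D\geq\frac12\binom{n-1}{h-1}+O(n^{h-2})$ force a $1$-factorization, with no assumption on codegrees. The constant $\frac12$ is best possible, and at density near $\frac12$ an explicit parity condition is necessary and sufficient. It also follows that, for all $h\geq2$ and $\alpha>0$, the chromatic index of an $h$-uniform hypergraph with maximum degree at least $\alpha n^{h-1}$ can be computed in polynomial time.
\end{abstract}
\subjclass[2020]{05C70, 05C65, 05C15, 05C85}
\keywords{parallelism, factorization, edge-coloring, chromatic index, Baranyai's theorem, absorption}
\maketitle

\section{Introduction}

Every row of the two arrays below is a partition of $\{1,\dots,6\}$ into pairs.
\[
\begin{array}{ccc}
14&25&36\\ 15&26&34\\ 16&23&45\\ 13&24&56\\ 12&35&46
\end{array}
\hspace{3cm}
\begin{array}{ccc}
14&25&36\\ 15&26&34\\ 16&24&35\\ \cdot&\cdot&\cdot\\ \cdot&\cdot&\cdot
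\end{array}
\]
The left array uses each of the 15 pairs once. The right array starts in the same way, but it cannot be continued without repeating a pair. To see why, label $1,2,3$ by $1\in\Z_2$ and label $4,5,6$ by $0$. Each unused pair sums to $0$, whereas the whole set sums to $1$. We shall prove that labelings of this sort explain every failure in large dense set systems.

Let $\lambda K_n^h$ consist of $\lambda$ copies of each $h$-subset of an $n$-set. A \emph{parallel class} of a hypergraph is a set of edges that partitions the vertices. A \emph{$1$-factorization}, or \emph{parallelism}, is a partition of the edges into parallel classes. Baranyai \cite{Bar} proved that $K_n^h$ has one whenever $h\mid n$, and Cameron \cite[Question 1.2]{Cam} asked which partial parallelisms can be extended.

Most work on this question assumes that the given part is a complete hypergraph on a subset of the vertices. See H\"aggkvist and Hellgren \cite{HH} for $1$-factorizations, and Bahmanian and Newman \cite{BN}, Bahmanian and Haghshenas \cite{BH}, and Wang, Feng and Wang \cite{WFW} for factors of higher degree. In that setting the uncolored edges are highly symmetric, and amalgamation turns the question into a system of inequalities, as in \cite{BH}. We consider the setting in which whole parallel classes are prescribed. The uncolored edges then form a regular hypergraph that need have no symmetry.

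\begin{question}\label{prob}
When can given edge-disjoint parallel classes of $\lambda K_n^h$ be extended to a $1$-factorization? More generally, which regular hypergraphs have a $1$-factorization?
\end{question}

The second question is NP-complete already for cubic graphs \cite{Hol}, so some density is needed. For large graphs, Csaba, K\"uhn, Lo, Osthus and Treglown \cite{CKLOT} proved the $1$-factorization conjecture, and Chen, Folz and Shan \cite{CFS} recently proved the overfull conjecture with a sharp degree bound. For $h\geq3$, the closest result is due to Cheng, Glock and Lane \cite{CGL}, who settled a conjecture of Glock, K\"uhn and Osthus \cite{GKO}. They showed that a large regular $h$-uniform hypergraph with $h\mid n$ has a $1$-factorization if every $(h-1)$-set lies in at least $(\frac12+o(1))n$ edges. Here we solve Problem \ref{prob}, for large $n$, at every positive density and for every $h$.

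Let $h,K\geq2$ be integers. A $D$-regular hypergraph $\cc G$ on an $n$-set $V$ is \emph{$(h,K)$-dense} if $n/K\leq D\leq n^K$, its edges have at most $h$ vertices, and no $j$-set occurs as an edge more than $KD/n^{j-1}$ times. For example, every $D$-regular $\cc G\subseteq\lambda K_n^h$ with $D\geq\alpha n^{h-1}$ is $(h,K)$-dense for some $K=K(h,\lambda,\alpha)$.

A \emph{labeling} is a map $\ph$ from $V$ to an abelian group. The \emph{value} $\ph(S)$ of a set of vertices is the sum of its labels, and the value of a set of edges is the sum of the values of its members. The \emph{cut} of $\ph$ is the set of edges of nonzero value. We call $\ph$ \emph{balanced} if its cut can be partitioned into $D$ matchings, possibly empty, each of value $\ph(V)$.

\begin{theorem}\label{main}
For all $h$ and $K$ there is $C$ with the following property. An $(h,K)$-dense $D$-regular hypergraph on at least $C$ vertices has a $1$-factorization if and only if every labeling whose cut has at most $CD$ edges is balanced.
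\end{theorem}

Thus only a bounded number of edges per color can matter, although each color must receive at least $n/h$ edges. Near density $\frac12$ the condition becomes explicit. For $A\subseteq V$ and $i\in\{0,1\}$, let $W(A,i)$ be the set of edges $e$ with $|e\cap A|\not\equiv i\pmod 2$.

\begin{theorem}\label{parity}
Let $h\geq3$, $\lambda\geq1$ and $\varepsilon=(4h)^{-h}$. There is $C'$ such that the following holds whenever $n\geq C'$, $h\mid n$, and $\cc G\subseteq\lambda K_n^h$ is $D$-regular.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $D\geq(\frac12-\varepsilon)\lambda\binom{n-1}{h-1}$, then $\cc G$ has a $1$-factorization if and only if $W(A,i)$ can be partitioned into pairs of disjoint edges whenever $|A|\equiv in/h\pmod2$.
\item If $D\geq\frac\lambda2\binom{n-1}{h-1}+C'n^{h-2}$, then $\cc G$ has a $1$-factorization.
\end{enumerate}
\end{theorem}

Part (b) implies the theorem of \cite{CGL}, and it allows codegrees to be zero. It also locates the threshold in Problem \ref{prob}.

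\begin{corollary}\label{threshold}
Fix $h\geq3$, $\lambda\geq1$ and $0<\gamma<\frac12$, and let $n$ be a large multiple of $h$. Any set of at most $\frac\lambda2\binom{n-1}{h-1}-C'n^{h-2}$ edge-disjoint parallel classes of $\lambda K_n^h$ extends to a $1$-factorization. On the other hand, there is a set of $(\frac12+\gamma+o(1))\lambda\binom{n-1}{h-1}$ edge-disjoint parallel classes to which no further class can be added.
\end{corollary}

At every positive density, the condition in Theorem \ref{main} can be tested efficiently.

\begin{theorem}\label{algo}
For fixed $h$ and $K$, one can decide in polynomial time whether an $(h,K)$-dense hypergraph has a $1$-factorization. For fixed $h\geq2$, $\lambda\geq1$ and $\alpha>0$, one can compute in polynomial time the chromatic index of any $\cc G\subseteq\lambda K_n^h$ with maximum degree at least $\alpha n^{h-1}$.
\end{theorem}

The second statement does not assume regularity. To our knowledge it is new even for graphs when $\alpha$ is small. Our constants come from compactness arguments and are not explicit. The algorithm determines the number of colors, and we make no claim about constructing the coloring.

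Necessity is treated in Section \ref{nec}. Section \ref{sketch} reduces Theorem \ref{main} to two coloring statements, which are proved in Sections \ref{col1} and \ref{col2} with the help of lemmas from Section \ref{abs}. Theorem \ref{parity} and Corollary \ref{threshold} are proved in Section \ref{par}, and Theorem \ref{algo} in Section \ref{alg}.

Throughout, edges are nonempty sets of vertices, and repeated edges are regarded as distinct. The \emph{codegree} of two vertices is the number of edges containing both. A \emph{proper $D$-coloring} gives each edge a color from $[D]=\{1,\dots,D\}$ so that every color class is a matching. The \emph{chromatic index} is the least $D$ for which one exists. We write $\one_S$ for the indicator vector of $S$, and $f\gg g$ when $g=o(f)$.

\section{Necessary Conditions}\label{nec}

\begin{lemma}\label{necessary}
Suppose that a $D$-regular hypergraph has a $1$-factorization.
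\begin{enumerate}[label=\textup{(N\arabic*)}]
\item Every labeling is balanced.
\item If the hypergraph is $h$-uniform and $|A|\equiv in/h\pmod2$, then $W(A,i)$ can be partitioned into pairs of disjoint edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Each of the $D$ parallel classes has value $\ph(V)$, and deleting edges of value zero does not change this. For (N2), each parallel class $M$ satisfies $\sum_{e\in M}(|e\cap A|-i)=|A|-in/h$, so it contains an even number of edges of $W(A,i)$.
\end{proof}

We next show that the matchings in a small balanced cut may be taken to have bounded size.

\begin{lemma}\label{dickson}
Let $\cc A$ be a finite subset of an abelian group and let $\tau$ be an element of the group. There are $b_0=b_0(\cc A)$ and $b_1=b_1(\cc A,\tau)$ such that every finite multiset over $\cc A$ with sum $\tau$ splits into one part of sum $\tau$ and size at most $b_1$, and further parts of sum $0$ and size at most $b_0$.
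\end{lemma}
\begin{proof}
Remove a minimal submultiset of sum $\tau$, and then repeatedly remove minimal nonempty submultisets of sum $0$. By Dickson's lemma, a set of nonnegative integer vectors of fixed dimension has finitely many minimal members. So only finitely many parts are possible.
\end{proof}

\begin{lemma}\label{bounded}
Given $h$, $C$ and $\cc A$, there is $b$ with the following property. Let $F$ be a hypergraph with at most $CD$ edges, each having at most $h$ vertices and a value in $\cc A$. If $F$ has a proper $D$-coloring in which every class has value $\tau$, then it has such a coloring with at most $b$ edges in each class.
\end{lemma}
\begin{proof}
Some class has at most $C$ edges. Hence there are finitely many possible $\tau$, and one constant $b_1$ serves for all of them. The set $X$ of vertices of degree at least $D/(4hb_0)$ has at most $4h^2b_0C$ members. Put $b=b_1+4h^2b_0^2C+2C+b_0$.

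By Lemma \ref{dickson}, a class with more than $b$ edges contains a nonempty part of value $0$ and size at most $b_0$ that avoids $X$. This part meets fewer than $D/4$ classes, while at least $D/2$ classes have at most $2C$ edges. Move it to such a class that it does not meet. The receiving class has at most $b$ edges afterwards, so the process ends with the required coloring.
\end{proof}

\section{Sketch of Proof}\label{sketch}

Let $\cc G$ be $(h,K)$-dense. Then
\begin{equation}\label{codeg}
\text{every codegree is at most }hKD/n.
\end{equation}
For $v\notin S$, let $\mu_v(S)$ be the multiplicity of the edge $S\cup\{v\}$, and put $\mu_v(S)=0$ for $v\in S$. Let $a=hK+1$ and $\beta=a^{-2}$. Define a graph $J$ on $V$ by joining $u$ and $v$ when $\sum_S\min\{\mu_u(S),\mu_v(S)\}\geq\beta D$. For each edge $uv$ of $J$, fix at least $\beta D$ pairs of edges of the form $(S\cup\{u\},S\cup\{v\})$ with $u,v\notin S$, no edge lying in two of the pairs. We call them the \emph{twin pairs} of $uv$.

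\begin{lemma}\label{indep}
The graph $J$ has no independent set of size $a$.
\end{lemma}
\begin{proof}
We have $\mu_v(S)\leq KD/n^{|S|}$, so $\sum_S\max_v\mu_v(S)\leq hKD$. A sum of nonnegative numbers is at most their maximum plus the sum of their pairwise minima. An independent set of size $a$ would therefore give $aD\leq hKD+\binom a2\beta D<aD$.
\end{proof}

From here to the end of Section \ref{abs}, we suppose that Theorem \ref{main} fails. Then there is a sequence of $(h,K)$-dense hypergraphs without $1$-factorizations whose $j$th member has at least $j$ vertices and has all labelings with at most $jD$ cut edges balanced. Asymptotic notation refers to this sequence and is uniform over vertices, edges and colors. We pass to subsequences freely and take $n$ large. In particular,
\begin{equation}\label{hyp}
\text{every labeling whose cut has $O(D)$ edges is balanced.}
\end{equation}

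The next two lemmas are proved in Section \ref{abs}. Given a partition $V_0,V_1,\dots,V_t$ of $V$, put $V'=V\setminus V_0$. The \emph{type} of $y\in\R^{V'}$ is $\iota(y)=(\sum_{v\in V_i}y_v)_{i\in[t]}$, and the type of $S\subseteq V'$ is $\iota(S)=\iota(\one_S)$. Given a set $\cc T$ of types, call an edge \emph{ordinary} if it lies in $V'$ and its type is in $\cc T$, and \emph{exceptional} otherwise.

\begin{lemma}\label{partition}
Along a subsequence there are a fixed $t$, a fixed finite $\cc T\subseteq\Z^t$, and partitions $V_0,\dots,V_t$ such that
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $|V_0|=o(n)$, and $|V_i|=\Omega(n)$ for $i\in[t]$;
\item for $i\in[t]$, any two vertices of $V_i$ are joined in $J$ by $\Omega(n^{\ell-1})$ paths of length $\ell$, for some $\ell=O(1)$;
\item each type in $\cc T$ is the type of $\Omega(nD)$ ordinary edges;
\item each vertex of $V'$ lies in $o(D)$ exceptional edges.
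\end{enumerate}
\end{lemma}

There are thus $o(nD)$ exceptional edges. Let $L$ be the lattice generated by $\cc T$, let $Q=\Z^t/L$, and for $v\in V_i$ with $i\in[t]$ let $\ph(v)\in Q$ be the image of the $i$th unit vector. Ordinary edges have value $0$.

Let $P,N\subseteq V'$ be disjoint. A \emph{$(P,N)$-switch} is a pair $(M^+,M^-)$ of edge-disjoint matchings of ordinary edges that cover exactly $P\cup B$ and $N\cup B$ respectively, for some set $B$ disjoint from $P\cup N$.

\begin{lemma}\label{switch}
If $P,N\subseteq V'$ are disjoint sets of size $O(1)$ with $\ph(P)=\ph(N)$, then there is a random $(P,N)$-switch with $O(1)$ edges that uses each edge $e$ with probability $O\big((|e\cap(P\cup N)|+1/n)/D\big)$. Each vertex lies in $B$ with probability $O(1/n)$.
\end{lemma}

Call a proper $D$-coloring of the exceptional edges \emph{good} if each class has $o(n)$ edges and, for each color $c$, the set $W_c$ of vertices missing $c$ has $\ph(W_c)=0$. Here $W_c\subseteq V'$, since all $D$ edges at a vertex of $V_0$ are exceptional.

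\begin{proposition}\label{complete}
Every good coloring extends to a $1$-factorization.
\end{proposition}

\begin{proposition}\label{good}
A good coloring exists.
\end{proposition}

Together these contradict the choice of the sequence, and with (N1) they prove Theorem \ref{main}. Only Proposition \ref{good} uses \eqref{hyp}.

Lattices of edge types were used to find a single perfect matching by Keevash, Knox and Mycroft \cite{KKM} and by Han \cite{Han}. Our proof of Proposition \ref{complete} follows the plan of Delcourt and Postle \cite{DP}: set aside a random reserve and an absorber for all its divisible subsets, correct the degrees as in \cite{GKLO}, and apply a nibble. We construct the absorber by a different method, from circulations. Its building blocks are relatives of the transformers of \cite{BKLO}, the fake edges of \cite{CGL} and the templates of Montgomery \cite{Mon}.

Besides Hall's theorem, integrality of flows and standard concentration inequalities, we use three published results.

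\begin{theorem}[Ehard, Glock and Joos \cite{EGJ}]\label{egj}
Let $0<\delta<1$, $r\geq2$ and $\epsilon=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\cc H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\epsilon^2})$ edges. Suppose we are given at most $\exp(\Delta^{\epsilon^2})$ functions $f:E(\cc H)\to\R_{\geq0}$, each with $\sum_ef(e)\geq\Delta^{1+\delta}\max_ef(e)$. Then $\cc H$ has a matching $M$ with $\sum_{e\in M}f(e)=(1\pm\Delta^{-\epsilon})\sum_ef(e)/\Delta$ for each given $f$.
\end{theorem}

\begin{theorem}[Kahn \cite{Kahn}]\label{kahn}
Let $r$ be fixed and $\Delta\to\infty$. A hypergraph with edges of size at most $r$, degrees at most $\Delta$ and codegrees $o(\Delta)$ has list chromatic index at most $(1+o(1))\Delta$.
\end{theorem}

\begin{theorem}[Valiant \cite{Val}]\label{valiant}
For every $m$ there is an acyclic digraph with $O(m)$ arcs, with $m$ sources called inputs and $m$ sinks called outputs, in which any $j$ inputs are joined to any $j$ outputs by $j$ vertex-disjoint paths.
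\end{theorem}

In Theorem \ref{valiant} we may assume that all degrees are bounded, by replacing the arcs entering and leaving each node with binary trees.

\section{Colorings I}\label{col1}

Fix a good coloring. A \emph{cell} is a pair $(v,c)\in V'\times[D]$, and it is \emph{free} if $v\in W_c$. Let $\cc U$ consist of the ordinary edges and the free cells. A \emph{tile} is a subset of $\cc U$ of the form $\{e\}\cup(e\times\{c\})$. A set is \emph{tileable} if it can be partitioned into tiles. Proposition \ref{complete} says that $\cc U$ is tileable.

Define \emph{weights} in $\Z^{V'}\oplus Q^{[D]}$ by
\[
w(e)=(-\one_e;\,0),\qquad w(v,c)=(\one_v;\ \ph(v)\text{ in coordinate }c),
\]
and extend $w$ additively to sets. Tiles have weight zero. So does $\cc U$, because each vertex has as many free cells as ordinary edges and $\ph(W_c)=0$ for all $c$.

An edge \emph{involves} its vertices, and a cell involves its vertex and its color. A family of objects is \emph{$\theta$-sparse} if each vertex is involved in at most $\theta D$ of them and each color in at most $\theta n$. The cells that are not free form an $o(1)$-sparse set.

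Let $R$ be a nonempty set of $O(1)$ vertices and colors, called \emph{roots}. Put $\pi=1$ on $R$, $\pi=1/n$ on the other vertices, and $\pi=1/D$ on the other colors. A random set $T\subseteq\cc U$ of size $O(1)$ is \emph{$\kappa$-spread around $R$} if it never contains a cell with both coordinates in $R$, and
\[
\Pr(e\in T)\leq\kappa\,\frac{|e\cap R|+1/n}{D},\qquad \Pr((v,c)\in T)\leq\kappa\,\pi(v)\pi(c).
\]
Summing these bounds shows that $T$ meets a given $\theta$-sparse set with probability $O(\kappa\theta)$. By \eqref{codeg}, it involves a given vertex outside $R$ with probability $O(\kappa/n)$. It involves a given color outside $R$ with probability $O(\kappa/D)$.

\begin{lemma}\label{greedy}
Let $\theta\geq n^{-1/2}$, $\kappa\geq1$ and $\kappa^2\theta=o(1)$. Let $U\subseteq\cc U$ be $\theta$-sparse, let $(R_j)$ be a $\theta$-sparse family of root sets, and let $T_j$ be $\kappa$-spread around $R_j$. Then the $T_j$ have outcomes that are disjoint from each other and from $U$, and whose union is $O(\kappa\theta)$-sparse.
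\end{lemma}
\begin{proof}
There are at most $2\theta nD$ indices $j$, and we treat them in turn. Let $B$ be a large constant. A vertex is \emph{full} once it has been involved as a non-root in $B\kappa\theta D$ outcomes, and a color is full after $B\kappa\theta n$ such outcomes. We never use a full vertex or color as a non-root again.

The union of the outcomes therefore stays $O(B\kappa\theta)$-sparse, and the next $T_j$ meets it or $U$ with probability $O(B\kappa^2\theta)=o(1)$. Only $O(n/(B\kappa))$ vertices and $O(D/(B\kappa))$ colors are full, so $T_j$ involves a full non-root with probability $O(1/B)<1/2$. Hence a suitable outcome exists.
\end{proof}

The proof of the following lemma is in Section \ref{abs}.

\begin{lemma}\label{omni}
Let $Z\subseteq\cc U$ be $O(n^{-\gamma})$-sparse, where $0<\gamma<1/2$ is fixed. There is an $o(1)$-sparse set $A$ with $Z\subseteq A\subseteq\cc U$ such that $A\setminus Y$ is tileable for every $Y\subseteq Z$ of weight zero.
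\end{lemma}

\begin{lemma}\label{fractional}
Suppose that $\cc U'\subseteq\cc U$ has weight zero and that $\cc U\setminus\cc U'$ is $o(1)$-sparse. Then the tiles inside $\cc U'$ can be given masses $(1+o(1))/D$ so that the tiles through each element of $\cc U'$ have total mass exactly $1$.
\end{lemma}
\begin{proof}
All norms are maximum norms. Let $E'$ be the set of edges in $\cc U'$, and for $z\in\R^{E'}$ put $\partial z(v)=\sum_{e\ni v}z(e)$. Let $\cc W$ be the space of $y\in\R^{V'}$ whose type is in the real span of $L$. We first find a linear map $P:\cc W\to\R^{E'}$ with
\begin{equation}\label{inverse}
\partial Py=y,\qquad\|Py\|=O(\|y\|/D).
\end{equation}

For distinct $u,v\in V_i$, the $(\{u\},\{v\})$-switch of Lemma \ref{switch} lies in $E'$ with probability $1-o(1)$. Let $z_{uv}$ be the expectation of $\one_{M^+}-\one_{M^-}$ conditional on this event, and let $z_{uu}=0$. The average $z_u$ of $z_{uv}$ over $v\in V_i$ satisfies
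\[
\partial z_u=\one_u-\one_{V_i}/|V_i|,\qquad |z_u(e)|=O\big((\one_e(u)+1/n)/D\big).
\]
So $P_0y=\sum_uy_uz_u$ satisfies \eqref{inverse} whenever $\iota(y)=0$. For general $y\in\cc W$, expand $\iota(y)$ in a fixed basis of the span of $L$ chosen from $\cc T$. The coefficients are $O(n\|y\|)$. Share each one equally among the $\Omega(nD)$ edges of $E'$ of its type, and call the result $P_1y$. Then $\|P_1y\|=O(\|y\|/D)$ and $\iota(\partial P_1y)=\iota(y)$. Hence $Py=P_1y+P_0(y-\partial P_1y)$ satisfies \eqref{inverse}.

Identify tiles with pairs $(e,c)$. For a function $z$ on the tiles inside $\cc U'$, put $\partial z(v,c)=\sum_{e\ni v}z(e,c)$. Let $\cc Y$ be the space of real functions $y$ on cells that vanish outside $\cc U'$ and satisfy $\sum_cy(v,c)=0$ for all $v$ and $y(\cdot,c)\in\cc W$ for all $c$. By \eqref{codeg}, every element of $\cc U'$ lies in $(1-o(1))D$ tiles inside $\cc U'$. Let $x_0$ share mass $1$ equally among those through each edge. Let $y_0$ equal $1-\partial x_0$ on the cells of $\cc U'$ and $0$ elsewhere. Then $\|y_0\|=o(1)$, and $y_0\in\cc Y$ since $w(\cc U')=0$.

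Given $y\in\cc Y$, put $\tilde z(\cdot,c)=Py(\cdot,c)$. By linearity, $\sum_{c\in[D]}\tilde z(e,c)=0$ for each $e$. Restrict $\tilde z$ to the tiles inside $\cc U'$, and for each $e$ subtract its mean over those through $e$. Call the result $\Phi y$. Each mean is $o(\|y\|/D)$, since only $o(D)$ colors were omitted. At each cell of $\cc U'$ only $o(D)$ edges were omitted. Thus $\partial\Phi y\in\cc Y$ and $\|y-\partial\Phi y\|=o(\|y\|)$. It follows that $\partial\Phi$ is invertible on $\cc Y$, with an inverse of norm at most $2$. The masses $x_0+\Phi(\partial\Phi)^{-1}y_0$ are as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{complete}]
Put $\zeta=1/(200(h+1)^2)$ and $p=n^{-\zeta/(4h)}$. Form $Z$ by taking each element of $\cc U$ independently with probability $p$. Every element lies in $(1-o(1))D$ tiles, and any two lie in $O(D/n)$ common tiles. By McDiarmid's inequality, a given element lies in at least $p^hD/2$ tiles whose other elements are all in $Z$, except with probability $\exp(-\Omega(p^{2h}n))$. As $|\cc U|$ is polynomial in $n$, we can fix a $3p$-sparse $Z$ for which this holds at every element.

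Take $A$ from Lemma \ref{omni}. It is tileable, so $\cc U'=\cc U\setminus A$ has weight zero and Lemma \ref{fractional} applies. Keep each tile inside $\cc U'$ independently with probability $\sqrt n$ times its mass. By Chernoff's inequality, we may assume that each element of $\cc U'$ lies in $\sqrt n\pm n^{1/3}$ kept tiles, and that any two lie in at most $n^{1/4}$.

Pad the kept tiles to size $h+1$ with new private elements, and apply Theorem \ref{egj} with $\Delta=\sqrt n+n^{1/3}$ and $\delta=1/2$. For each vertex of $V'$ and each color, use the function that counts the elements of a tile involving it. Each of these functions has total $\Omega(n^{3/2})$. We obtain disjoint tiles that cover all of $\cc U'$ except an $O(n^{-\zeta})$-sparse set.

For each uncovered $\omega\in\cc U'$, choose uniformly a tile through $\omega$ whose other elements are in $Z$. These other elements form a set that is $O(p^{-h})$-spread around the vertices and colors involved in $\omega$. Since $p^{-2h}n^{-\zeta}=o(1)$, Lemma \ref{greedy} makes these tiles disjoint. What remains of $\cc U$ is $A\setminus Y$ for some $Y\subseteq Z$. It has weight zero, so $w(Y)=0$, and therefore it is tileable.
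\end{proof}

\section{Colorings II}\label{col2}

We now prove Proposition \ref{good}. We extend $\ph$ to $V_0$, and then color the exceptional edges so that every class has $o(n)$ edges and value $\ph(V)$. Such a coloring is good.

Let $s$ be the number of elements of $Q$ represented by integer vectors of $\ell_1$-norm at most $h^2$. All labels and edge values below are among these elements. Put $\eta_i=(100hs^2)^{-i-1}$.

\subsection{Labeling $V_0$}
A \emph{star edge} at $x\in V_0$ is an edge $e$ with $e\cap V_0=\{x\}$, and its \emph{kind} is $\ph(e\setminus\{x\})$. By \eqref{codeg}, all but $o(D)$ edges at $x$ are star edges. Let $m_x(q)$ count those of kind $q$. Choose a \emph{level} $i\in\{0,\dots,s\}$ for $x$ such that no $m_x(q)$ lies in $[\eta_{i+1}D,\eta_iD)$. Call $q$ \emph{large} at $x$ if $m_x(q)\geq\eta_iD$. At least one kind is large.

Divide $V_0$ into \emph{families} according to the level and the set of large kinds. Passing to a subsequence, we may assume that the size of each family is bounded or tends to infinity. Independently for each $x$, choose a large kind $q(x)$ with probability proportional to $m_x$, and put $\ph(x)=-q(x)$.

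Consider an unbounded family of $N$ vertices, and distinct large kinds $q,q'$. Let $E(q,q')$ be the set of star edges of kind $q$ at those vertices $x$ of the family with $q(x)=q'$. These edges have value $q-q'$. The expected size of $E(q,q')$ is
\[
\sum_x\frac{m_x(q)\,m_x(q')}{\sum_{q''\text{ large}}m_x(q'')}.
\]
This is $\Omega(ND)$ and is symmetric in $q$ and $q'$. The variance is at most $ND^2$. By Chebyshev's inequality, we can fix the labels so that in every case
\begin{equation}\label{symmetric}
|E(q,q')|=\Omega(ND),\qquad |E(q,q')|-|E(q',q)|=o(ND).
\end{equation}

\subsection{Edges of rare value}
Passing to a subsequence, we may assume that each nonzero element of $Q$ is the value of either $O(D)$ edges or $\gg D$ edges. Call it \emph{rare} or \emph{abundant} accordingly. Let $Q_0$ be the subgroup generated by the abundant values, and let $\psi:V\to Q/Q_0$ be the reduction of $\ph$.

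Let $X$ consist of the vertices in bounded families and the vertices that lie in at least $\eta_{s+1}D$ edges of rare value. Then $|X|=O(1)$, and $X\subseteq V_0$ by (S4). Let $F$ be the set of edges that have rare value or meet $X$. These $O(D)$ edges are exceptional, and each vertex outside $X$ lies in at most $2\eta_{s+1}D$ of them.

The labeling $v\mapsto(\psi(v),\one_{\{v\}\cap X})\in(Q/Q_0)\oplus\Z^X$ has its cut inside $F$, so it is balanced by \eqref{hyp}. Color its cut accordingly. The other edges of $F$ avoid $X$ and have $\psi$-value zero, and we color them greedily. By Lemma \ref{bounded}, we obtain a proper coloring of $F$ whose classes $M_1,\dots,M_D$ satisfy
\begin{equation}\label{core}
|M_c|=O(1),\qquad \ph(V)-\ph(M_c)\in Q_0.
\end{equation}

\subsection{Pairing star edges}
Take an unbounded family and distinct large kinds $q,q'$. Discard from $E(q,q')$ and $E(q',q)$ the $O(D)$ edges that meet $X$. The remaining edges have abundant values, so they are not in $F$. By \eqref{symmetric}, we can choose subsets of equal size that omit $\gg D$ edges from each of the two sets, but only $o(D)$ edges at any vertex. To do so, keep the same proportion $1-o(1)$ of each set at every vertex of the family, up to rounding.

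Pair the two subsets by a uniformly random bijection. The number of pairs containing two given vertices of the family is hypergeometric with mean $O(D/N)$. So with high probability all these numbers are $o(D)$. By (S4), an edge of one subset meets $o(D)$ edges of the other, so the expected number of pairs of intersecting edges is $o(D)$. Fix a bijection for which both estimates hold, and dissolve the intersecting pairs. Each remaining pair has value $0$.

Do this for every unbounded family and every $\{q,q'\}$. Call the star edges of kind $q(x)$ at $x\in V_0\setminus X$ \emph{spare}; they have value $0$. Call an exceptional edge \emph{loose} if it is not in $F$, not paired and not spare. Loose edges avoid $X$, and their values are zero or abundant. Each abundant value is taken by $\gg D$ loose edges. Moreover,
\begin{equation}\label{low}
\begin{gathered}
\text{a vertex of $V_0\setminus X$ of level $i$ lies in at most}\\
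\text{$(s+3)\eta_{i+1}D$ edges that are loose or in $F$.}
\end{gathered}
\end{equation}
In particular, every vertex outside $X$ lies in at most $\rho D$ such edges, where $\rho=(s+3)\eta_1$.

\subsection{Loose edges}
Let the abundant values $q_1,\dots,q_r$ be taken by $m_1\leq\dots\leq m_r$ loose edges. We claim that there are integers $m_{cj}=m_j/D+O(1)$ with
\begin{equation}\label{targets}
\sum_cm_{cj}=m_j\ \text{ for all }j,\qquad \ph(M_c)+\sum_jm_{cj}q_j=\ph(V)\ \text{ for all }c.
\end{equation}
Regularity gives $D\ph(V)=\sum_e\ph(e)=\ph(F)+\sum_jm_jq_j$. So if $g=\ph(V)-\sum_j\lfloor m_j/D\rfloor q_j$, then $Dg$ is a sum of $O(D)$ edge values. As $Q$ is finitely generated, $g$ lies in a fixed finite set. By \eqref{core}, each $g-\ph(M_c)$ is then an integer combination of the $q_j$ with bounded coefficients. This gives numbers $m_{cj}$ satisfying the second condition in \eqref{targets}.

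The vector $(m_j-\sum_cm_{cj})_j$ has entries $O(D)$ and lies in the lattice $\{y\in\Z^r:\sum_jy_jq_j=0\}$. It is therefore a sum of $O(D)$ members of a fixed basis of this lattice and their negatives. Sharing these evenly among the colors proves the claim. The $m_{cj}$ are positive, since $m_j\gg D$.

For $j=1,\dots,r$ in turn, give $m_{cj}$ loose edges of value $q_j$ to each color $c$, so as to minimize the number of intersecting pairs of edges with the same color. Suppose that one of these edges, say $e$ of color $c$, is in such a pair. At most $h\rho D$ colors occur on edges meeting $e$, and these colors have received at most $2h\rho m_j$ loose edges of value $q_j$. The class $c$ has at most $2rm_j/D$ edges, and they meet at most $2rh\rho m_j$ loose edges. Since $(2+2r)h\rho<1$, some loose edge $e'$ of value $q_j$ is of neither sort. Exchanging the colors of $e$ and $e'$ contradicts minimality. So the coloring stays proper.

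Every class now has value $\ph(V)$, and everything we add from here on has value $0$. Color the loose edges of value $0$ one at a time. At least $D/2$ colors are available for each, and we take a least used one. There are $o(nD)$ exceptional edges, so each class has $o(n)$ edges. All uncolored exceptional edges meet $V_0$, so this bound will persist.

\subsection{Pairs and spare edges}
Treat the unbounded families in turn. For a family of level $i$, regard each of its pairs as one edge with at most $2h$ vertices. This hypergraph has codegrees $o(D)$. Its degrees are at most $(1-\eta_i)D$, because each vertex of the family outside $X$ has at least $\eta_iD$ spare edges. By \eqref{low} and (S4), at least $(1-\eta_i/2)D$ colors are missing at all vertices of any given pair. Theorem \ref{kahn} colors the pairs from these lists.

Finally, treat the vertices $x\in V_0\setminus X$ in turn. The uncolored edges at $x$ are its $\Omega(D)$ spare edges, and equally many colors are missing at $x$. By (S4), each of these edges meets the classes of only $o(D)$ of these colors. By \eqref{codeg}, each such class meets only $o(n)\cdot O(D/n)=o(D)$ of these edges. Hall's theorem therefore matches the spare edges to the missing colors properly. This proves Proposition \ref{good}.\qed

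\section{Switches and Absorbers}\label{abs}

This section proves Lemmas \ref{partition}, \ref{switch} and \ref{omni}, which completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Lemma \ref{partition}]
We first find $\delta>0$ and a subsequence along which only $o(n)$ vertices have degree below $\delta n$ in $J$. If there is none, then for each $\delta>0$ there is $f(\delta)>0$ such that at least $f(\delta)n$ vertices have degree below $\delta n$, for all large $n$. Put $\delta_1=1$ and $\delta_{j+1}=\min\{\delta_j,f(\delta_j)/(2a)\}$. We can then choose $v_a,\dots,v_1$ in this order so that $v_j$ has degree below $\delta_jn$ and is neither equal nor adjacent to an earlier choice. This contradicts Lemma \ref{indep}.

Let $t$ be greatest such that, along a further subsequence, $V$ has a partition into sets $U_1,\dots,U_t$ of size $\Omega(n)$ with $o(n^2)$ edges of $J$ between different sets. A random transversal of such a partition is almost surely independent, so $t<a$. By maximality there is $\delta'>0$ such that any division of a set $U_i$ into two sets of size at least $\delta n/4$ is crossed by at least $\delta'n^2$ edges of $J$.

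Pass to a subsequence in which each type, taken with respect to $U_1,\dots,U_t$, belongs to $\Omega(nD)$ or to $o(nD)$ edges of $\cc G$. Let $\cc T$ consist of the types of the first sort. Choose $\xi\to0$ such that at most $\xi^2nD$ edges have other types. Let $V_0$ consist of the vertices that lie in more than $\xi D$ of these edges, together with the vertices that have fewer than $\delta n/2$ neighbors in their own set $U_i$. Put $V_i=U_i\setminus V_0$. Then (S1) and (S3) hold, and (S4) follows from \eqref{codeg}.

For (S2), take distinct $u,v\in V_i$. Let $R_1$ be the neighborhood of $u$ in $U_i$. Obtain $R_{j+1}$ from $R_j$ by adding all vertices of $U_i$ with at least $\delta'n/2$ neighbors in $R_j$. While $|U_i\setminus R_j|\geq\delta n/4$, this adds at least $\delta'n/2$ vertices. So $v$ has at least $\delta n/4$ neighbors in $R_j$ for some $j=O(1)$. By induction and the pigeonhole principle, each vertex of $R_j$ is the end of $\Omega(n^{\ell-1})$ walks of length $\ell$ from $u$, for some $\ell\leq j$. The same then holds for $v$, with $2\leq\ell\leq j+1$. Only $O(n^{\ell-2})$ of these walks fail to be paths.
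\end{proof}

\begin{proof}[Proof of Lemma \ref{switch}]
Since $\iota(P)-\iota(N)\in L$, there are two lists of $O(1)$ types from $\cc T$ with
\[
\iota(P)+\sum_j\tau_j^-=\iota(N)+\sum_j\tau_j^+.
\]
Choose independent uniformly random ordinary edges of these types, forming sets $E^-$ and $E^+$. Pair the vertices of $P$ and $E^-$ with the vertices of $N$ and $E^+$ so that paired vertices lie in the same $V_i$. For each pair $(u,v)$, choose uniformly a path $u=z_0,\dots,z_\ell=v$ as in (S2). For each of its steps, choose uniformly a twin pair $(S\cup\{z_{j-1}\},S\cup\{z_j\})$. Let $M^+$ consist of $E^+$ and the first members of the chosen twin pairs. Let $M^-$ consist of $E^-$ and the second members.

Each choice introduces new vertices: those of an edge, of the interior of a path, or of a set $S$. Abandon the process if one of them is in $P\cup N$ or was introduced earlier. By (S2), (S3) and \eqref{codeg}, each choice introduces any given vertex with conditional probability $O(1/n)$. So the process is abandoned with probability $O(1/n)$.

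An edge $e$ is chosen for $E^+\cup E^-$ with probability $O(1/(nD))$. It is chosen in a twin pair with probability $O(1/D)$ times the expected number of its vertices that lie on the paths. This gives the stated bound for $e$. By (S4), all chosen edges are then ordinary with probability $1-o(1)$. Condition on this and on the process being completed. Now $M^+$ is a matching covering exactly $P$ and the introduced vertices, and $M^-$ is a matching covering exactly $N$ and the introduced vertices. Delete any edges common to both.
\end{proof}

For the rest of this section we use the notation of Section \ref{col1}. An \emph{absorber} for $S\subseteq\cc U$ is a set $T\subseteq\cc U\setminus S$ such that both $T$ and $T\cup S$ are tileable.

\begin{lemma}\label{single}
Every nonempty $S\subseteq\cc U$ of size $O(1)$ and weight zero has a random absorber that is $O(1)$-spread around the vertices and colors involved in $S$.
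\end{lemma}
\begin{proof}
Given a $(P,N)$-switch and distinct colors $c,c'$, put
\[
G=M^+\cup M^-\cup(B\times\{c,c'\}),
\]
\[
I=(P\times\{c\})\cup(N\times\{c'\}),\qquad I'=(N\times\{c\})\cup(P\times\{c'\}).
\]
If all these cells are free, then $G\cup I$ and $G\cup I'$ are both tileable: give one of the two colors to each matching. We call $G$ a \emph{gadget} for $I\to I'$.

Since $w(S)=0$, there is a set of triples $o=(v,e,c)$ in which each incidence $v\in e$ with $e\in S$, and each cell $(v,c)\in S$, appears exactly once. For each $o$, choose uniformly a vertex $u_o$ in the part $V_i$ containing $v$, and a color $d_o$. Also choose uniformly a color $c^*$, and a color $c_e$ for each edge $e\in S$. Let $U_c$ and $U_e$ be the sets of $u_o$ whose triples contain $c$ and $e$ respectively. Both have value zero. Using Lemma \ref{switch}, take random gadgets for
\begin{align*}
\{(v,c),(u_o,d_o)\}&\to\{(u_o,c),(v,d_o)\}&&\text{for each }o,\\
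U_c\times\{c\}&\to U_c\times\{c^*\}&&\text{for each color $c$ involved in }S,\\
U_e\times\{c^*\}&\to U_e\times\{c_e\}&&\text{for each edge }e\in S,\\
\{(u_o,c_e),(v,d_o)\}&\to\{(v,c_e),(u_o,d_o)\}&&\text{for each }o.
\end{align*}
Let $T$ be the union of the gadgets and the right-hand sides. Every cell of $T$ has a random vertex or a random color. With probability $1-o(1)$, the random vertices (including those of the sets $B$) and random colors are distinct non-roots, all cells are free, and the edges of the gadgets are distinct and outside $S$. Condition on this event. Then $T$ is $O(1)$-spread by Lemma \ref{switch}.

The gadgets together with their right-hand sides partition $T$. The gadgets together with their left-hand sides and the tiles $\{e\}\cup(e\times\{c_e\})$ for $e\in S$ partition $T\cup S$. So both sets are tileable.
\end{proof}

Fix a basis $\ell_1,\dots,\ell_k$ of $L$. Call a weight $g$ \emph{short} if $g=\pm w(v,c)$ for some cell, or if $g=(y;0)$ with $\iota(y)\in L$ and $0<\|y\|_1\leq h+\max_j\|\ell_j\|_1$. A short weight involves the vertices and colors at which it has a nonzero coordinate. It always involves a vertex, so $g\neq-g$. The weights of the elements of $\cc U$ are short.

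\begin{lemma}\label{pieces}
For each short $g$ there is a random subset of $\cc U$ of weight $g$ that is $O(1)$-spread around the vertices and colors involved in $g$.
\end{lemma}
\begin{proof}
Let $I(v,c)=\{f\}\cup((f\setminus\{v\})\times\{c\})$, where $f$ is a uniformly random ordinary edge at $v$. This has weight $-w(v,c)$. For a uniformly random vertex $u$ in the part containing $v$ and a uniformly random color $d$, the set $\{(v,d),(u,c)\}\cup I(u,d)$ has weight $w(v,c)$. These sets deal with the weights that involve a color.

If $g=(y;0)$, choose $c$ uniformly. Then $g=\sum_vy_vw(v,c)$, and we take a union of $\|y\|_1$ independently drawn sets of the above forms. In each case, with probability $1-o(1)$ the elements drawn are distinct, all cells are free, and no cell has two root coordinates. Conditioning on this gives the required set, by \eqref{codeg}.
\end{proof}

We call an outcome in Lemma \ref{pieces} a \emph{piece}. A \emph{relation} is a list of $O(1)$ short weights with sum zero, and it involves whatever its terms involve. A multiset of short weights is \emph{symmetric} if each $g$ occurs as often as $-g$.

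\begin{lemma}\label{relations}
Let $Z\subseteq\cc U$ be $\theta$-sparse, where $n^{-1/2}\leq\theta=o(1)$. There is an $O(\sqrt\theta\log n)$-sparse multiset $\cc R$ of relations with the following property. For every $Y\subseteq Z$ of weight zero there is $\cc R_Y\subseteq\cc R$ whose terms, together with the weights of the elements of $Y$, form a symmetric multiset.
\end{lemma}
\begin{proof}
We work with formal sums of symbols $[g]$, subject only to $[-g]=-[g]$ and $[0]=0$. We shall reduce $\sum_{\omega\in Y}[w(\omega)]$ to zero by adding and subtracting relations. The number of uses of each relation will have a bound that is independent of $Y$. We let $\cc R$ contain that many copies of the relation and of its negative.

Let $N=\Theta(\sqrt\theta n)$ be a power of two, and put $m=\sqrt\theta D$, so that $N=O(m)$. Choose distinct vertices $x^i\in V_i$ for $x\in[N]$ and $i\in[t]$. Choose a map $\sigma:V'\cup[D]\to[N]$ that sends $O(n/N)$ vertices and $O(D/N)$ colors to each point. For $v\in V_i$ put $\bar v=\sigma(v)^i$. For $u,v$ in the same part, call $\langle u,v\rangle=[(\one_u-\one_v;0)]$ an \emph{arc}. Put $\ell_j\langle x\rangle=[(\sum_i\ell_j(i)\one_{x^i};0)]$.

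\emph{Step 1.} For a cell $(v,c)\in Y$ with $v\in V_i$, put $x=\sigma(c)$ and replace $[w(v,c)]$ by
\[
[w(x^i,c)]+\langle v,\bar v\rangle+\langle\bar v,x^i\rangle.
\]
For an edge $e\in Y$, let $x$ be the image under $\sigma$ of its first vertex in a fixed order. Since $\iota(e)\in L$, we can replace $-[w(e)]$ by $O(1)$ terms $\pm\ell_j\langle x\rangle$ together with $\langle v,\bar v\rangle+\langle\bar v,x^i\rangle$ for each $i$ and each $v\in e\cap V_i$. This needs one relation per element of $Z$. Each color is involved $O(\theta n)$ times, and each vertex $O(\theta nD/N)=O(m)$ times.

\emph{Step 2.} Fix a color $c$ and put $x=\sigma(c)$. Let $y_i$ be the number of cells of $Y$ in $V_i\times\{c\}$. As $w(Y)=0$, we have $y\in L$, so $y=\sum_jb_j\ell_j$ with integers $b_j=O(\theta n)$. For each $j$, use $b_j$ times the relation that replaces $\sum_i\ell_j(i)[w(x^i,c)]$ by $\ell_j\langle x\rangle$. This removes the terms $[w(x^i,c)]$, and the same bounds hold as in Step 1.

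\emph{Step 3.} The sum now consists of arcs and of $\sum_{j,x}b_j(x)\ell_j\langle x\rangle$, where $b_j(x)=O(m)$. Its total weight is zero, and arcs have type zero. Hence $\sum_xb_j(x)=0$ for each $j$. The flow sending $(b_j(x)-b_j(x'))/N$ from $x$ to $x'$ has net outflow $b_j(x)$ at $x$. So there is an integer flow with these outflows and with values $O(m/N)$. For each unit that it sends from $x$ to $x'$, replace $\ell_j\langle x\rangle-\ell_j\langle x'\rangle$ by $\sum_i\ell_j(i)\langle x^i,x'^i\rangle$. Each vertex is involved $O(m)$ times.

\emph{Step 4.} Only arcs remain. Their total weight is zero, so they form an integer circulation on each $V_i$. If $v$ is not one of the $x^i$, then $\langle v,\bar v\rangle$ is the only arc at $v$, and so its coefficient is zero. Thus on each $V_i$ we have a circulation $f$ on $N$ vertices with $|f(u,v)|\leq z(u,v)$. The integer capacities $z$ are independent of $Y$, and their sum at each vertex is at most some $m'=O(m)$.

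Rounding $f/2$ to an integer circulation gives $f=f_1+f_2$, where $f_1$ and $f_2$ are integer circulations bounded by $\lceil z/2\rceil$. Divide the $N$ vertices into ordered pairs. For $j=1,2$, let $p_j$ send each vertex to the $j$th member of its pair. In $f_j$, replace each arc $\langle u,v\rangle$ by
\[
\langle u,p_ju\rangle+\langle p_ju,p_jv\rangle+\langle p_jv,v\rangle.
\]
The outer terms cancel, because $f_j$ is a circulation. Each vertex is involved $O(m'+N)$ times. We are left with two circulations on disjoint sets of $N/2$ vertices, with capacity at most $m'+N$ at each vertex. Repeat this on each of them. The capacity at a vertex never exceeds $m'+2N$, and after $\log_2N$ rounds no arcs remain. In all, each vertex is involved $O(m\log n)$ times.
\end{proof}

\begin{proof}[Proof of Lemma \ref{omni}]
By Lemmas \ref{greedy} and \ref{pieces}, we can add to $Z$ disjoint pieces of weight $-w(\omega)$, one for each $\omega\in Z$. This gives an $O(n^{-\gamma})$-sparse set $Z^*\supseteq Z$ of weight zero. Apply Lemma \ref{relations} to $Z^*$. Below, ``sparse'' means $O(n^{-\gamma/2}\log n)$-sparse.

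Take a piece for each term of each relation in $\cc R$. These pieces and the one-element subsets of $Z^*$ are the \emph{terminals}. For each pair $\{g,-g\}$, let $m_g$ be the number of terminals of weight $\pm g$. If $m_g>0$, take a digraph of bounded degree from Theorem \ref{valiant} with $m_g$ inputs and outputs. Assign the terminals of weight $g$ to distinct inputs and those of weight $-g$ to distinct outputs, and delete the unassigned inputs and outputs. Write $y^+$ for the terminal at an input $y$, and $y^-$ for the terminal at an output $y$. For each internal node $y$, take pieces $y^+$ and $y^-$ of weights $g$ and $-g$.

The weights of all these pieces form a sparse family. By Lemmas \ref{greedy} and \ref{pieces}, we can choose the pieces disjoint from each other and from $Z^*$, with a sparse union. Call the following sets \emph{designated}:
\begin{enumerate}[label=(\roman*)]
\item the union of the pieces of a relation in $\cc R$;
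\item $y^+\cup y^-$, for an internal node $y$;
\item $y^+\cup z^-$, for an arc $yz$ of one of the digraphs.
\end{enumerate}
They have weight zero and size $O(1)$. They form a sparse family, because the digraphs have bounded degree. By Lemmas \ref{greedy} and \ref{single}, they have absorbers that are disjoint from each other, from $Z^*$ and from the pieces, and whose union is sparse. Let $A$ be the union of $Z^*$, the pieces and the absorbers.

Let $Y\subseteq Z$ have weight zero. Then so does $Y'=Z^*\setminus Y$. Call a terminal \emph{active} if it comes from $Y'$ or from $\cc R_{Y'}$. Each digraph has equally many active inputs and outputs, so we can join them by disjoint paths. Take the designated sets belonging to the relations outside $\cc R_{Y'}$, the internal nodes off the paths, and the arcs on the paths. They partition the union of $Y'$ and the pieces chosen for relations and nodes. Tile each of them together with its absorber, and tile every other absorber on its own. This tiles $A\setminus Y$.
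\end{proof}

\section{Parity}\label{par}

In the next proof, implicit constants depend only on $h$ and $\lambda$.

\begin{proof}[Proof of Theorem \ref{parity}]
Necessity in (a) is (N2). For sufficiency in (a) and for (b), Theorem \ref{main} shows that it is enough to prove that a labeling $\ph$ with $O(D)$ cut edges is balanced. Let $Y$ be the set of the $O(1)$ vertices that lie in at least $\varepsilon D$ cut edges.

\emph{The form of $\ph$.} If $v\notin Y$, then a proportion at least $\frac12-2\varepsilon$ of all $(h-1)$-sets have value $-\ph(v)$. So at most two labels occur outside $Y$.

Suppose that two labels $a\neq b$ occur. Let $A$ be the set of vertices outside $Y$ labeled $a$, and put $p=|A|/n$. An $(h-1)$-set that avoids $Y$ and has $j$ vertices in $A$ has value $(h-1)b+j(a-b)$. If $p$ or $1-p$ were below $1/(4h)$, a single value would have proportion at least $3/4-o(1)$, which is impossible. Hence each of $j=0,1,2$ has proportion at least $(4h)^{1-h}-o(1)>4\varepsilon$. The three corresponding values must therefore lie in $\{-a,-b\}$, and this forces $2(a-b)=0$. Some edge avoiding $Y$ has value zero, so $hb+i(a-b)=0$ for some $i\in\{0,1\}$.

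Each of the two labels occurs on $\Omega(n)$ vertices, and hence on a vertex that lies in $O(D/n)$ cut edges. Counting the edges of value zero at these two vertices gives $2D-O(D/n)\leq\lambda\binom n{h-1}$. So two labels cannot occur in case (b), if $C'$ is large enough.

If only one label $b$ occurs outside $Y$, then $hb=0$, and we put $a=b$, $A=\varnothing$ and $i=0$. In both cases $|W(A,i)|=O(D)$. Also, for any $A'\subseteq V$, the labeling $\ph'$ that equals $a$ on $A'$ and $b$ elsewhere satisfies
\begin{equation}\label{parityvalues}
\ph'(e)=(|e\cap A'|-i)(a-b),\qquad\ph'(V)=(|A'|-in/h)(a-b).
\end{equation}

\emph{The choice of $A'$.} Start with $A'=A$, and write $W=W(A',i)$. While some vertex lies in more than $D/2$ edges of $W$, move it into or out of $A'$. Each move decreases $|W|$. If $A'$ differs from $A$ in a bounded number $j$ of vertices, then $W$ differs from $W(A,i)$ in at least $(j-o(1))D$ edges. As both sets have at most $|W(A,i)|$ edges, $|A\triangle A'|$ stays bounded.

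When the process stops, let $x$ be a vertex of greatest degree $m\leq D/2$ in $W$. If $|A'|\not\equiv in/h\pmod2$, move $x$ as well. Now $|A'|\equiv in/h\pmod 2$. The vertex $x$ has degree at most $D-m$ in $W$, and every other vertex has degree at most $m+o(D)$ in $W$. The set $W$ can be partitioned into pairs of disjoint edges: by assumption in case (a), and because it is empty in case (b).

Let $Y'=Y\cup(A\triangle A')\cup\{x\}$, and let $F$ consist of $W$ and all edges meeting $Y'$. An \emph{item} is one of the pairs of $W$, or a single edge of $F\setminus W$. It suffices to color the items with $D$ colors so that items sharing a vertex get different colors. Indeed, each class then has $\ph'$-value $0=\ph'(V)$ by \eqref{parityvalues}. It covers each vertex of $Y'$ once, and $\ph=\ph'$ outside $Y'$, so its $\ph$-value is $\ph(V)$. Since $F$ contains the cut of $\ph$, this shows that $\ph$ is balanced.

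\emph{Coloring the items.} Let $X\supseteq Y'$ be the set of the $O(n^{1/3})$ vertices of degree at least $Dn^{-1/3}$ in $F$. An item is \emph{special} if one of its edges has at least two vertices in $X$. By \eqref{codeg} there are $o(D)$ special items. Any item meets only $o(D)$ others at vertices outside $X$.

First give distinct colors to the $D$ items containing $x$. Let $\cc P_x$ be the set of pairs among them, so that $|\cc P_x|\leq D-m$. Next color the other special items greedily. Apart from $o(D)$ items, each of them meets only colored items in $\cc P_x$, and it meets at most
\[
\min\{D-m,\,2hm+o(D)\}\leq\frac{2h}{2h+1}D+o(D)
\]
of those. So $\Omega(D)$ colors are available.

Each uncolored pair has at most two vertices in $X$. We claim that, for a small constant $\delta>0$, every nonempty set $\cc P$ of uncolored pairs has a member that meets at most $(1-\delta)D$ members of $\cc P\cup\cc P_x$. Suppose not, with $\delta\leq1/100$. Then $m\geq0.49D$, and every member of $\cc P$ has two vertices of degree at least $0.4D$ in $W$. The number $g$ of such vertices is bounded independently of $\delta$. Since $|\cc P|\geq(1-\delta)D-(D-m)\geq0.4D$, some two of them lie together in at least $0.4D/g^2$ members of $\cc P$. Such a member meets at most $D-0.4D/g^2+o(D)$ pairs, which is a contradiction for small $\delta$.

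By the claim, the uncolored pairs can be ordered so that $\Omega(D)$ colors are available for each in its turn. If we take a least used available color at every greedy step, then each class has $O(1)$ items.

Every remaining item is a single edge whose only vertex in $X$ is some $y\in Y'\setminus\{x\}$. Treat these vertices $y$ in turn. There are at least $D/2-o(D)$ uncolored edges at $y$, and equally many missing colors. Each edge conflicts with $o(D)$ of these colors, and each color with $O(D/n)$ of these edges. Hall's theorem completes the coloring.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threshold}]
For the first statement, apply Theorem \ref{parity}(b) to the unused edges.

For the second, we use the familiar parity construction (compare \cite{CGL}), made regular by an exchange argument in the spirit of \cite{Bry}. Take an even integer $D=(\frac12-\gamma+o(1))\lambda\binom{n-1}{h-1}$ and a set $A$ of odd size $n/2+O(1)$. Let $E$ be the set of edges of $\lambda K_n^h$ for which $|e\cap A|$ is even. Then $Dn/h=(1-2\gamma+o(1))|E|$. The mean of $|e\cap A|$ over $E$ is $h/2+o(1)$, and the values $0$ and $2$ each occur on a positive proportion of $E$.

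Sort $E$ by $|e\cap A|$, and consider $\sum_e|e\cap A|$ over subsets of $E$ of size $Dn/h$. This sum is below $D|A|$ for the initial segment and above $D|A|$ for the final segment. Advancing one chosen edge by one position changes it by $0$ or $2$. Hence some subset has sum exactly $D|A|$, and so has average degree $D$ both on $A$ and on its complement.

Among these subsets, take $\cc G$ with the least sum of squared degrees. Suppose that $u$ and $v$ lie on the same side and $\deg u\geq\deg v+2$. Then some edge $S\cup\{u\}$ with $v\notin S$ is used more often than $S\cup\{v\}$, and exchanging one copy lowers the sum of squares. So $\cc G$ is $D$-regular. It has no parallel class, since $|A|$ is odd. By Theorem \ref{parity}(b), its complement in $\lambda K_n^h$ has a $1$-factorization, and this is the required set of classes.
\end{proof}

\section{The Algorithm}\label{alg}

We first show that balance can be tested by local search. The argument combines the sunflower method with bounded augmentation, as used in $n$-fold integer programming \cite{DHOW}.

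Let $F$ be a hypergraph with edges of size at most $h$, whose edges take at most $s$ distinct values in an abelian group. Let $\tau$ be an element of the group. A \emph{state} is a proper $D$-coloring of a subset of $F$ with at most $b$ edges in each class. Its \emph{cost} is the number of uncolored edges plus the number of classes whose value is not $\tau$.

\begin{lemma}\label{local}
There is $B=B(h,s,b)$ such that, if a state of cost zero exists, then the cost of any state of positive cost can be lowered by changing it on at most $B$ edges.
\end{lemma}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $B\to\infty$. The \emph{blocks} of a state are its $D$ color classes and its individual uncolored edges. Two blocks whose vertex sets contain a set $R$ are \emph{alike over $R$} if both or neither are color classes, and their edges can be numbered so that corresponding edges have the same value and the same intersection with $R$.

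We claim that, along a subsequence, the blocks of the given state can be divided into a fixed number of families, each with a \emph{kernel} $R$ over which its members are alike, such that each family either
\begin{enumerate}[label=(\roman*)]
\item is a single block with vertex set $R$, or
\item has a number tending to infinity of members that are pairwise disjoint outside $R$.
\end{enumerate}
Start by dividing the blocks according to likeness over $\varnothing$. If a family fails (ii), pass to a subsequence along which a largest subfamily that is pairwise disjoint outside $R$ has bounded size. Make each member of that subfamily a family of sort (i). Every other member shares a vertex $y\notin R$ with the subfamily. Divide these members according to $y$ and to likeness over $R\cup\{y\}$. This produces boundedly many families with larger kernels. Kernels have at most $hb$ vertices, so the process ends, and the claim follows.

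The \emph{role} of an edge consists of the family of its block and its number within the block. The role determines the value of the edge and its intersection with the kernel of that family. For a block of the given state or of a fixed state of cost zero, form the vector that counts its edges of each role. Append a coordinate equal to $1$ for a color class and $0$ otherwise. The two states have the same sum of vectors.

Apply Lemma \ref{dickson} to the vectors of the given state and the negatives of the vectors of the other, and choose a part containing a block of positive cost. We obtain $O(1)$ blocks $\cc B$ of the given state and $O(1)$ classes $\cc B^*$ of the state of cost zero. They contain equally many color classes, and equally many edges of each role.

By (ii), we may replace the blocks of $\cc B$ by distinct members of the same families, so that their vertices outside their own kernels avoid each other and all kernels. This keeps their total cost positive. Now regroup their edges, role by role, after the pattern of $\cc B^*$, and reuse their colors. Two edges of a new class can meet only in a vertex that lies in both of their kernels. The corresponding edges of $\cc B^*$ would then meet too, which they do not. So the new classes are matchings of value $\tau$. We have lowered the cost by changing $O(1)$ edges, a contradiction.
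\end{proof}

\begin{proof}[Proof of Theorem \ref{algo}]
Take $C$ from Theorem \ref{main}. There are finitely many instances with $n<C$, so assume that $n\geq C$. Construct the graph $J$ of Section \ref{sketch}. For each $Y\subseteq V$ with $|Y|\leq2hC/\beta$, partition $V$ into the single vertices of $Y$ and the components of $J-Y$. By Lemma \ref{indep}, the number $t$ of parts is bounded. Let $L_Y\subseteq\Z^t$ be generated by the types, with respect to this partition, that belong to more than $CD$ edges. Let $\ph_Y:V\to\Z^t/L_Y$ send each vertex to the image of the unit vector of its part. The cut of $\ph_Y$ has $O(D)$ edges.

We claim that $\cc G$ has a $1$-factorization if and only if every $\ph_Y$ is balanced. Necessity is (N1). Conversely, let $\ph$ have at most $CD$ cut edges, and let $Y$ be the set of vertices that lie in at least $\beta D/2$ of them. Then $|Y|\leq2hC/\beta$. If $uv$ is an edge of $J-Y$, then both members of some twin pair of $uv$ have value zero, so $\ph(u)=\ph(v)$. Thus $\ph$ is constant on the parts, and it vanishes on the generators of $L_Y$. Hence $\ph$ is the image of $\ph_Y$ under a homomorphism, and it is balanced because $\ph_Y$ is. Theorem \ref{main} proves the claim.

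There are polynomially many sets $Y$, and only finitely many possible lattices $L_Y$. So one constant $b$ from Lemma \ref{bounded} and one constant $B$ from Lemma \ref{local} serve for all instances. To test $\ph_Y$, start with its cut uncolored, and repeatedly search for a change of at most $B$ edges that lowers the cost. The initial cost is $O(D)$, so this takes polynomial time. By the two lemmas, the search reaches cost zero exactly when $\ph_Y$ is balanced.

Finally, let $\cc G\subseteq\lambda K_n^h$ have maximum degree $\Delta\geq\alpha n^{h-1}$. Its chromatic index lies between $\Delta$ and $h\Delta$. For each $D$ in this range, add $D-\deg v$ copies of the edge $\{v\}$ at every vertex $v$. The result is $D$-regular and $(h,K)$-dense for some $K=K(h,\lambda,\alpha)$. It has a $1$-factorization if and only if $\cc G$ has a proper $D$-coloring. Testing each $D$ gives the chromatic index.
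\end{proof}

\end{document}
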